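\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\vp}{\varphi}
\newcommand{\gr}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\innp}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{On the null controllability of the heat equation \\ in planar domains with rough boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study sums of Laplace eigenfunctions in finitely connected planar H\"older domains, a class that contains every bounded Lipschitz domain and the Koch snowflake.
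For both Dirichlet and Neumann conditions, we prove a spectral inequality with constant $\exp(C\la^\gamma)$ for some $\gamma<1$.
It follows that the heat equation in such a domain is null controllable, in any positive time, from any set of positive measure.
In Lipschitz domains we reach the optimal exponent $\gamma=\frac12$ up to logarithmic factors.
An example shows that null controllability can fail when the boundary is only rectifiable.
The proof combines conformal transformations with a Carleman estimate that is applied to all iterates of the Laplacian at once.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is quantitative unique continuation up to a rough boundary in the plane.
Our main result is a spectral inequality for sums of eigenfunctions.
It settles the null controllability problem for the heat equation in planar Lipschitz domains, and it also applies to many domains with fractal boundary.

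Let $\Om$ be a bounded domain, let $H=-\Delta$ carry either Dirichlet or Neumann conditions, and let $E\subset\Om$.
The heat equation is \textit{null controllable from $E$ in time $T$} if for every $u_0\in L^2(\Om)$ there is $g\in L^2(E\times(0,T))$ for which the solution to
\begin{equation}
\label{heat}
\del_t u+Hu=g\,\mathbf 1_E,\qquad u(0)=u_0,
\end{equation}
satisfies $u(T)=0$.
For smooth $\Om$ and open $E$, this property was established by Lebeau and Robbiano \cite{LR95} and by Fursikov and Imanuvilov \cite{FI96}.
Let $\mathcal E_\la$ be the real span of the eigenfunctions of $H$ with eigenvalue at most $\la$.
The method of \cite{LR95} rests on the \textit{spectral inequality}
\begin{equation}
\label{spec}
\norm{u}_{L^2(\Om)}\le \exp\left(C\la^{\gamma}\right)\norm{u}_{L^2(E)}\quad\text{for all } u\in\mathcal E_\la,
\end{equation}
which holds in smooth domains with $\gamma=\frac12$; see \cite{JL99,LZ98}.
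This exponent is optimal \cite{JL99,LL12}, but any $\gamma<1$ is enough for null controllability \cite{Mil10}.

Later work weakened the assumptions on the boundary.
Burq and Moyano \cite{BM23} proved \eqref{spec} with $\gamma=\frac12$ for $W^{2,\infty}$ boundaries and both boundary conditions.
The closest result to ours is due to Apraiz, Escauriaza, Wang, and Zhang \cite{AEWZ14}.
They treated the Dirichlet problem, with measurable $E$, in Lipschitz domains that are \textit{locally star-shaped}.
Polygons, convex domains, and $C^1$ domains have this property, but a Lipschitz graph whose slope oscillates strongly at every scale need not.
Star-shapedness gives a sign to the boundary term in the Rellich identity.
For the same reason, the boundary estimates for eigenfunctions in \cite{LMNN21} and \cite{ZZ23} assume a small Lipschitz constant and quasiconvexity, respectively.
To our knowledge, null controllability in a general Lipschitz domain has remained open even in the plane, and it has not been proved in any domain with fractal boundary.

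Let $k_\Om$ denote the distance in $\Om$ for the metric $|dz|/\dist(z,\del\Om)$.
A bounded domain is a \textit{H\"older domain} if, for some $z_0\in\Om$ and $C>0$,
$$k_\Om(z_0,z)\le C\log\frac{C}{\dist(z,\del\Om)}\quad\text{for all } z\in\Om.$$
John domains are H\"older domains \cite{GM85}, and hence so are Lipschitz domains and quasidisks.
Here is our main result.

\begin{thm}[Main Theorem]
\label{mainThm}
Let $\Om\subset\R^2$ be a bounded, finitely connected H\"older domain, none of whose boundary components is a point.
Let $H$ be the Dirichlet or the Neumann Laplacian in $\Om$.
There exists $\gamma=\gamma(\Om)\in\left(\frac12,1\right)$ so that for every measurable $E\subset\Om$ with $|E|>0$, inequality \eqref{spec} holds for all $\la\ge16$, with $C=C(\Om,E)$.

If $\del\Om$ is a union of disjoint chord-arc curves, and in particular if $\Om$ is any bounded Lipschitz domain, then
\begin{equation}
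\label{specLip}
\norm{u}_{L^2(\Om)}\le \exp\left(C\sqrt\la\,\log\la\,\log\log\la\right)\norm{u}_{L^2(E)}\quad\text{for all } u\in\mathcal E_\la,\ \la\ge16.
\end{equation}
\end{thm}

\begin{cor}[Null controllability]
\label{mainCor}
With $\Om$, $H$, $E$, and $\gamma$ as in Theorem \ref{mainThm}, equation \eqref{heat} is null controllable from $E$ in every time $T>0$.
For $T\le1$, the control may be chosen so that
$$\norm{g}_{L^2(E\times(0,T))}\le \exp\left(CT^{-\frac{\gamma}{1-\gamma}}\right)\norm{u_0}_{L^2(\Om)}.$$
In the chord-arc case, the factor may be replaced by $\exp\left(C_\varepsilon T^{-1-\varepsilon}\right)$ for any $\varepsilon>0$.
\end{cor}

The power of $\la$ in \eqref{specLip} cannot be lowered.
We do not know whether the logarithms can be removed.

Some hypothesis on $\Om$ is needed, as the following example shows.
For $n\ge2$, put $s_n=2^{-n}$ and attach to the square $Q=(0,1)\times(-1,0)$ the rooms and passages
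$$R_n=\left(s_n,\tfrac32s_n\right)\times\left(\tfrac12s_n,s_n\right),\qquad P_n=\left(s_n,s_n+s_n^4\right)\times\left[0,\tfrac12s_n\right].$$
The resulting domain is bounded by a rectifiable Jordan curve.
Let $H$ be its Dirichlet Laplacian, and let $\phi_n$ be the first Dirichlet eigenfunction of $R_n$, normalized to have maximum $1$ and extended by zero.
Jensen's inequality gives $\norm{e^{-TH}\phi_n}_{L^2}\ge \frac14s_n\exp\left(-8\pi^2Ts_n^{-2}\right)$.
On the other hand, $0\le e^{-tH}\phi_n\le1$, so
$$\int_0^T\!\!\int_Q\left|e^{-tH}\phi_n\right|^2\le\int_QH^{-1}\phi_n\le C\exp\left(-cs_n^{-3}\right).$$
The last bound holds because $H^{-1}\phi_n$ is uniformly bounded, harmonic off $R_n$, and zero on the boundary, so it decays exponentially along $P_n$.
Thus the observability inequality \eqref{obs} below, which is equivalent to null controllability, fails for $E=Q$ and every $T$.

Our use of a conformal map follows Davey's work \cite{Dav25} on Landis' conjecture for decaying potentials, which builds on \cite{LMNN25}.
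There, a conformal map converts the equation into one whose potential has a manageable size, and a unique continuation estimate for the new equation is then iterated.
Here, a conformal map flattens the boundary and moves all of its roughness into a density $q$, which is only in $L^p$ for some $p>1$.
A sum of eigenfunctions does not solve a scalar equation with a controlled potential, so the nodal set arguments of \cite{LMNN25,Dav25} are unavailable.
Instead, we iterate along the sequence $u,Hu,H^2u,\ldots$, in which each term is the source for the previous one.
After normalization, this sequence solves a system whose matrix is constant and almost normal.

We prove a Carleman estimate for such systems, with a weight adapted to $q$.
Within one wavelength of the boundary, we use H\"ormander's $\bar\del$ identity \cite{Hor65}.
Farther away, we use a commutator argument for a nearly harmonic weight, in the spirit of \cite{KSU07}.
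Weighted $\bar\del$ estimates were applied to eigenfunctions on surfaces in \cite{DF90}, and our local wavelength is modeled on the scale functions of \cite{Fef83,Chr91}.
The normalization of the sequence is a discrete counterpart of the Gaussian regularization in time used in \cite{Tat95}.

We write $B(x,R)$ for a disk, $\fint$ for an average, and $\mathcal M$ for the Hardy--Littlewood maximal operator.
The constants $c,C>0$ vary between occurrences and never depend on $\la$ or on the solution.
We write $X\approx X'$ when $cX\le X'\le CX$.

Section \ref{carleman} contains the Carleman estimate, stated on a cylinder for a general density.
In Section \ref{iteration}, we apply it to sequences of functions.
Section \ref{maps} introduces the conformal maps and bounds the weights that they produce.
Theorem \ref{mainThm} and Corollary \ref{mainCor} are proved in Section \ref{mainProof}.

\section{A Carleman estimate for singular densities}
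\label{carleman}

Let $\T=\R/2\pi\mathbb Z$.
Points of the cylinder $\T\times\R$ are written $w=x+iy$, and $|w-w'|$ is the distance in the cylinder.
Fix $b\in\left(0,\frac14\right]$ and $p_0>1$, and put $Y=\{|y|<2b\}$.
Let $q\in L^{p_0}(\T\times\R)$ be nonnegative and vanish for $|y|\ge3b$.
Assume that $q$ is smooth for $0<|y|<3b$, and that there
\begin{equation}
\label{qAssump}
q\le C_0y^{-2},\qquad |\gr q|\le C_0q/|y|.
\end{equation}
Let $\la\ge16$, let $\ka$ be a large parameter, and set $\La=\sqrt{\ka\la}$.
In this section, constants depend on $b$, $p_0$, $C_0$, and $\norm{q}_{L^{p_0}}$, but not on $\ka$.

We begin by defining the local wavelength.
Regarding $q$ as a periodic function in the plane, set
$$m(x,\rho)=\sup_{R\ge\rho}\left(\fint_{B(x,R)}(1+q)^{p_0}\right)^{\frac1{2p_0}},\qquad x\in\T,\ \rho>0.$$
Inclusions of disks show that for $\rho\le R$ and $|x-t|\le R$,
\begin{equation}
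\label{mProps}
m(x,R)\le m(x,\rho)\le\left(\frac R\rho\right)^{\frac1{p_0}}m(x,R),\qquad m(t,R)\le2m(x,R).
\end{equation}
Also, $1\le m(x,\rho)\le C\rho^{-1/p_0}$ for $\rho\le1$.
Hence $\rho\, m(x,\rho)$ is continuous in $\rho$ and increases from $0$ to $\infty$, at least as fast as $\rho^{1-1/p_0}$.
Define $r(x)$ by
$$\La\, r(x)\,m(x,r(x))=1.$$
Then
\begin{equation}
\label{rProps}
c\La^{-\frac{p_0}{p_0-1}}\le r(x)\le\La^{-1},\qquad r(x)\le C\left(r(t)+|x-t|\right).
\end{equation}
For the last bound, note that \eqref{mProps} gives $\La Rm(x,R)\ge\frac12$ when $R=r(t)+|x-t|$.

By \eqref{rProps}, $r(x)$ is comparable to the distance from $(x,0)$ to the graph of $r$.
A multiple of the regularized distance \cite[Chapter VI]{Ste70} therefore gives a smooth function $s$ on $\T$ with
$$r\le s\le Cr,\qquad |s'|\le C,\qquad |s''|\le C/s.$$
We take $\ka$ so large that $8s<b$.
For $w\in Y$, define
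$$\ell(w)=\max\{|y|,s(x)\},\qquad a(w)=\La\, m(x,\ell(w)).$$
Then $a\ell\ge1$ everywhere, and $a\approx1/\ell\approx1/s$ in the layer
$$O=\{|y|<8s(x)\}.$$
The size of our weight will be measured by
\begin{equation}
\label{ThetaDef}
\Theta=\La\,\sup_{x\in\T}\int_\T\int_{r(t)}^1m(t,\rho)\log\frac{10}{|x-t|}\,\frac{d\rho}\rho\,dt.
\end{equation}
Note that $\Theta\ge c\La$.

\begin{lem}[The weight]
\label{weightLemma}
There is a smooth function $\vp$ on $\overline Y$ so that, with $W=\Delta\vp$, the following hold.
\begin{enumerate}
\item $W\approx a/\ell$ and $|\gr W|\le CW/\ell$.
\item Where $|y|\ge s(x)$, we have $|\gr\vp|\ge ca$ and $|D^j\vp|\le C|y|^{1-j}|\gr\vp|$ for $j=2,3,4$.
\item $|\vp|\le C\Theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d\mu=\La\, m(t,\rho)\rho^{-1}\,d\rho\,dt$ on $\{t\in\T,\ r(t)\le\rho\le1\}$.
Set
$$\vp(w)=\frac12\int\log G\,d\mu,\qquad G=2\left(\cosh y-\cos(x-t)\right)+\rho^2=\left|2\sin\tfrac{w-t}2\right|^2+\rho^2.$$
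With $R=|w-t|+\rho$, we have $G\approx R^2$ and $|D^j\log G|\le CR^{-j}$ for $1\le j\le4$.
In particular, (3) holds.
Differentiation gives
\begin{equation}
\label{vpDer}
W=\int\frac{\rho^2\left(\cosh y+\cos(x-t)\right)}{G^2}\,d\mu,\qquad \del_y\vp=\sinh y\int\frac{d\mu}{G}.
\end{equation}

For the lower bounds, let $\rho_1$ be the larger of $\ell$ and $\sup_{|t-x|\le\ell}r(t)$.
By \eqref{rProps}, $\rho_1\approx\ell$ and $\rho_1\le\frac12$.
On the set where $|t-x|\le\ell$ and $\rho_1\le\rho\le2\rho_1$, we have $R\approx\ell$, and \eqref{mProps} gives $\La m(t,\rho)\approx a$.
This set therefore has $\mu$-measure comparable to $a\ell$.
Restricting the integrals in \eqref{vpDer} to it yields $W\ge ca/\ell$ and $|\del_y\vp|\ge ca|y|/\ell$.

For the upper bounds, \eqref{rProps} shows that $\ell\le CR$ on the support of $\mu$.
Thus $R\approx\ell+|x-t|+\rho$ there, and by \eqref{mProps},
$$\La\rho\, m(t,\rho)\le\La R\,m(t,R)\le2\La R\,m(x,R)\le CRa.$$
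It follows that
$$\int\frac{\rho^2}{R^4}\,d\mu\le Ca\int_\R\int_0^\infty\frac{d\rho\,dt}{(\ell+|t|+\rho)^3}\le\frac{Ca}\ell.$$
This bounds $W$.
Since $|\gr W|\le C\int\rho^2R^{-5}d\mu$, it also bounds $\ell|\gr W|$, and (1) follows.
Finally, $|y|\le R$, so for $j=2,3,4$,
$$|D^j\vp|\le C|y|^{2-j}\int R^{-2}\,d\mu\le C|y|^{1-j}|\del_y\vp|.$$
This completes the proof of (2).
\end{proof}

Let $\sA$ be a bounded operator on the real Hilbert space $l^2$ that satisfies
\begin{equation}
\label{AAssump}
\norm{\sA}\le2\la,\qquad |\sA^*\xi|^2-|\sA\xi|^2\le\la^{\frac32}|\xi|^2\quad\text{for all }\xi\in l^2.
\end{equation}
Set $\psi=\ka\vp$.
For $v\in H^1(Y;l^2)$, define
$$Pv=\Delta v+q\sA v,\qquad \mathcal N(v)=\int_YWe^{2\psi}\left(|\gr v|^2+a^2|v|^2\right).$$
Below, $\norm{\cdot}$ and $(\cdot,\cdot)$ denote the $L^2$ norm and inner product.

\begin{prop}[Carleman estimate]
\label{carlemanProp}
If $\ka$ is sufficiently large, independently of $\la$, then every compactly supported $v\in H^1(Y;l^2)$ with $Pv\in L^2$ satisfies
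\begin{equation}
\label{carlemanEst}
\ka\,\mathcal N(v)\le C\norm{e^\psi Pv}^2.
\end{equation}
\end{prop}

We prove the estimate in two overlapping regions and then patch.
Near the circle $y=0$, the density need not be square integrable, so we argue by duality.

\begin{lem}[Inside the layer]
\label{layerLemma}
Proposition \ref{carlemanProp} holds when $v$ is supported in $\{|y|\le4s(x)\}$.
\end{lem}

\begin{proof}
For scalar functions $g$ supported in $O$, write $\norm{g}_s^2=\int\left(|\gr g|^2+s^{-2}g^2\right)$.
Partition $\T$ into intervals $I_i$ on which $s\approx|I_i|$, and choose $x_i\in I_i$.
Then $O$ is covered by the disjoint rectangles $Q_i=I_i\times(-C|I_i|,C|I_i|)$.
On each of them,
$$|I_i|^2\left(\fint_{Q_i}q^{p_0}\right)^{\frac1{p_0}}\le Cr(x_i)^2m(x_i,r(x_i))^2=C\La^{-2}.$$
We apply the H\"older and Sobolev inequalities on each $Q_i$ and sum.
Since $\La^2=\ka\la$, the result is
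\begin{equation}
\label{formBound}
\la\int q\,g^2\le\frac C\ka\norm{g}_s^2.
\end{equation}
By Lemma \ref{weightLemma}, $\Delta\psi\approx\ka s^{-2}$ in $O$.

Let $\del=\frac12(\del_x-i\del_y)$, $\Phi=e^\psi\del v$, and $J=\norm{\Phi/s}$.
Since $v$ is real, $|\gr v|=2|\del v|$.
Put $\tilde\psi=\psi-\log s$, so that $\Delta\tilde\psi\ge s^{-2}$ in $O$ for large $\ka$.
Integration by parts gives
$$4J^2=\int e^{2\tilde\psi}|\gr v|^2=\int\left|\gr\left(e^{\tilde\psi}v\right)\right|^2+\int\left(|\gr\tilde\psi|^2+\Delta\tilde\psi\right)e^{2\tilde\psi}|v|^2.$$
Consequently,
\begin{equation}
\label{hardy}
\norm{e^\psi|v|/s}_s\le2J,\qquad \mathcal N(v)\le CJ^2.
\end{equation}

Now let $\mathcal D=e^\psi\bar\del e^{-\psi}$, acting on complex $l^2$-valued functions.
Its formal adjoint is $\mathcal D^*=-e^{-\psi}\del e^\psi$, and $[\mathcal D^*,\mathcal D]=\frac12\Delta\psi$.
Thus, for compactly supported $\zeta\in H^1(O)$,
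\begin{equation}
\label{hormander}
\norm{\mathcal D\zeta}^2=\norm{\mathcal D^*\zeta}^2+\frac12\int\Delta\psi\,|\zeta|^2.
\end{equation}
With $X_1=\del_x-i\psi_y$ and $X_2=\del_y+i\psi_x$, we have $2\mathcal D=X_1+iX_2$ and $2\mathcal D^*=-X_1+iX_2$.
The diamagnetic inequality $|\gr|\zeta||^2\le|X_1\zeta|^2+|X_2\zeta|^2$ and \eqref{hormander} then give
\begin{equation}
\label{diamagnetic}
\int|\gr|\zeta||^2\le4\norm{\mathcal D^*\zeta}^2+\int\Delta\psi\,|\zeta|^2.
\end{equation}

By \eqref{hormander}, $|(\zeta,\Phi/s^2)|\le J\norm{\zeta/s}\le C\ka^{-1/2}J\norm{\mathcal D\zeta}$.
The Riesz representation theorem produces $h\in L^2(O)$ with
$$\mathcal D^*h=\Phi/s^2\ \text{ in } O,\qquad \norm{h}\le C\ka^{-\frac12}J.$$
By ellipticity, $h\in H^1_{\rm loc}(O)$.
Let $\chi$ be a smooth function of $y/s(x)$ that equals $1$ for $|y|\le5s$ and vanishes for $|y|\ge7s$, and set $\tilde h=\chi sh$.
Since $|\gr(\chi s)|\le C$, we have $\norm{\mathcal D^*\tilde h}\le J+C\norm{h}\le CJ$.
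Then \eqref{diamagnetic} shows that
\begin{equation}
\label{dualBound}
\norm{|\tilde h|}_s^2\le CJ^2+C\ka\norm{h}^2\le CJ^2.
\end{equation}

We have $J^2=(\Phi,\mathcal D^*h)$ and, in the weak sense, $\mathcal D\Phi=\frac14e^\psi(Pv-q\sA v)$.
Using \eqref{formBound}, \eqref{hardy}, and \eqref{dualBound}, we obtain
$$J^2\le\norm{e^\psi Pv}\norm{h}+\la\int q\,\frac{e^\psi|v|}s\,|\tilde h|\le C\ka^{-\frac12}J\norm{e^\psi Pv}+\frac C\ka J^2.$$
For large $\ka$, this gives $\ka J^2\le C\norm{e^\psi Pv}^2$, and \eqref{hardy} finishes the proof.
\end{proof}

\begin{lem}[Outside the layer]
\label{outerLemma}
Proposition \ref{carlemanProp} holds when $v$ is supported in $\{|y|\ge2s(x)\}$.
\end{lem}

\begin{proof}
Since $q$ is smooth near the support of $v$, we have $v\in H^2$, and we may assume that $v$ is smooth.
We work in $\{|y|>s(x)\}$, where we write $d=|y|=\ell$ and $\tau=|\gr\psi|$.
By Lemma \ref{weightLemma},
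\begin{equation}
\label{psiBounds}
\Delta\psi=\ka W,\qquad W\approx\frac ad,\qquad \tau\ge c\ka a\ge a\ge\frac1d,\qquad |D^j\psi|\le C\tau d^{1-j}\quad(j=2,3,4).
\end{equation}
In particular, $d^{-2}\le CW\le Ca^2$.
By \eqref{qAssump}, $q$ is comparable to $q(w)$ on $B(w,d/4)$.
Hence $q\le Cm(x,d)^2$ and $\la q\le Ca^2$.
Let $V=q\sA$, with symmetric part $V_+$ and antisymmetric part $V_-$.
From \eqref{qAssump} and \eqref{AAssump},
\begin{equation}
\label{VBounds}
\norm{V}\le Ca^2,\qquad \norm{\gr V}\le\frac{Ca^2}d,\qquad |V^*\xi|^2-|V\xi|^2\le(\la q)^{\frac32}q^{\frac12}|\xi|^2\le CWa^2|\xi|^2,
\end{equation}
where the norms are pointwise operator norms.

Set $g=e^\psi v$ and $\mathcal R=\int W\left(|\gr g|^2+\tau^2|g|^2\right)$.
Since $\mathcal N(v)\le C\mathcal R$, it suffices to bound $\ka\mathcal R$.
We have $e^\psi Pv=Sg+Ag$, where
$$S=\Delta+\tau^2+V_+,\qquad A=-2\gr\psi\cdot\gr-\Delta\psi+V_-.$$
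Integration by parts gives
\begin{align*}
2(Sg,Ag)={}&4\int\Big[\sum_{j,k}\del_j\del_k\psi\innp{\del_jg,\del_kg}+D^2\psi(\gr\psi,\gr\psi)|g|^2\Big]\\
&+\int\Big[-\Delta^2\psi\,|g|^2+2\innp{(\gr\psi\cdot\gr V_+)g,g}-2\sum_j\innp{\del_jg,(\del_jV_-)g}+\tfrac12\left(|Vg|^2-|V^*g|^2\right)\Big].
\end{align*}
By \eqref{psiBounds} and \eqref{VBounds}, the second line is at least $-C\mathcal R$.

Let $e=\gr\psi/\tau$, and let $n$ be its rotation by a right angle.
Write $g_e$, $g_n$, $\psi_{ee}$, $\psi_{en}$, $\psi_{nn}$ for the components of $\gr g$ and $D^2\psi$ in this frame.
Because $\psi_{ee}+\psi_{nn}=\ka W$, the integrand in the first line equals
\begin{equation}
\label{frame}
\ka W\tau^2|g|^2+\psi_{nn}\left(|\gr g|^2-\tau^2|g|^2\right)+(\psi_{ee}-\psi_{nn})|g_e|^2+2\psi_{en}\innp{g_e,g_n}.
\end{equation}
Since $2\tau g_e=-Ag-\Delta\psi\, g+V_-g$, the last two terms in \eqref{frame} are bounded in absolute value by
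$$\frac Cd\left(|Ag|+\left(\frac\tau d+a^2\right)|g|\right)|\gr g|\le\frac18|Ag|^2+CW\left(|\gr g|^2+\tau^2|g|^2\right).$$
For the second term, we use that any smooth real function $\omega$ satisfies
\begin{equation}
\label{energy}
\int\omega\left(|\gr g|^2-\tau^2|g|^2\right)=\int\Big[-\omega\innp{Sg,g}+\omega\innp{V_+g,g}-\innp{\gr\omega\cdot\gr g,g}\Big].
\end{equation}
When $\omega=\psi_{nn}$, we have $|\omega|\le C\tau/d$ and $|\gr\omega|\le C\tau/d^2$.
The right side of \eqref{energy} is then at most $\frac18\norm{Sg}^2+C\mathcal R$ in absolute value.
Collecting these bounds,
\begin{equation}
\label{almost}
\norm{e^\psi Pv}^2\ge\frac12\norm{Sg}^2+4\ka\int W\tau^2|g|^2-C\mathcal R.
\end{equation}

Finally, take $\omega=W$ in \eqref{energy}.
We have $|\gr W|\le CW/d\le CW\tau$.
Since $\ka W\le C\tau^2$, we also have $W|Sg||g|\le\ka^{-1}|Sg|^2+CW\tau^2|g|^2$.
It follows that
$$\mathcal R\le\frac C\ka\norm{Sg}^2+C\int W\tau^2|g|^2.$$
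With \eqref{almost}, this gives $\norm{e^\psi Pv}^2\ge(c\ka-C)\mathcal R$, which proves the lemma for large $\ka$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carlemanProp}]
Let $\chi_1$ be a smooth function of $y/s(x)$ that equals $1$ for $|y|\le2s$ and vanishes for $|y|\ge4s$.
Let $\chi_2=1-\chi_1$.
The derivatives of $\chi_j$ are supported in $O$, where $W\approx a^2\approx s^{-2}$, so
$$|P(\chi_jv)|^2\le2|Pv|^2+CW\left(|\gr v|^2+a^2|v|^2\right).$$
Lemmas \ref{layerLemma} and \ref{outerLemma} now show that
$$\ka\,\mathcal N(v)\le2\ka\,\mathcal N(\chi_1v)+2\ka\,\mathcal N(\chi_2v)\le C\norm{e^\psi Pv}^2+C\mathcal N(v).$$
For large $\ka$, the last term is absorbed by the left side.
\end{proof}

\section{The iterative proposition}
\label{iteration}

From now on, $\ka$ is fixed so that Proposition \ref{carlemanProp} holds, and constants may depend on it.
Thus $\La\approx\sqrt\la$.
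We apply the Carleman estimate to a sequence in which each function is the source term for its predecessor.
The coupling constants are
\begin{equation}
\label{alphaDef}
\alpha_k=\min\left\{\la^{\frac34}\sqrt{k+1},\ 2\la\right\},\qquad k=0,1,2,\ldots.
\end{equation}
They increase slowly enough for \eqref{AAssump} to hold.
They also reach $2\la$, which will make the normalized iterates of a function in $\mathcal E_\la$ decay geometrically.

\begin{prop}[Iterative proposition]
\label{iterativeProp}
Let $v_0,v_1,\ldots$ be real-valued functions with $\sum_k\norm{v_k}_{H^1(Y)}^2<\infty$ that are weak solutions to
$$-\Delta v_k=\alpha_k\,q\,v_{k+1}\ \text{ in } Y.$$
Then, with $\Theta$ as in \eqref{ThetaDef},
$$\int_{\{|y|<b\}}q\,v_0^2\le e^{C\Theta}\sum_{k\ge0}\norm{v_k}^2_{H^1(\{b<|y|<2b\})}.$$
\end{prop}

\begin{proof}
Define $\sA$ on $l^2$ by $(\sA\xi)_k=\alpha_k\xi_{k+1}$.
Then $\norm{\sA}\le2\la$ and, with $\alpha_{-1}=0$,
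$$|\sA^*\xi|^2-|\sA\xi|^2=\sum_{k\ge0}\left(\alpha_k^2-\alpha_{k-1}^2\right)\xi_k^2\le\la^{\frac32}|\xi|^2.$$
Therefore \eqref{AAssump} holds, and $v=(v_k)_{k\ge0}$ satisfies $Pv=0$.

Choose $\eta\in C_c^\infty(-2b,2b)$ with $\eta=1$ on $[-b,b]$.
Then $P(\eta(y)v)=2\eta'\del_yv+\eta''v$ is supported in $\{b\le|y|<2b\}$.
We apply Proposition \ref{carlemanProp} to $\eta v$.
Since $W\ge c$, $a\ge1$, and $|\psi|\le C\Theta$, we get
$$\norm{v_0}^2_{H^1(\{|y|<b\})}\le e^{C\Theta}\sum_{k\ge0}\norm{v_k}^2_{H^1(\{b<|y|<2b\})}.$$
As $q\in L^{p_0}$, the H\"older and Sobolev inequalities bound $\int_{\{|y|<b\}}qv_0^2$ by a constant multiple of the left side.
\end{proof}

\section{Transformation maps}
\label{maps}

Let $\Om$ be as in Theorem \ref{mainThm}.
We now parametrize a neighborhood of each boundary component by a half-cylinder, transfer the equation, and estimate $\Theta$.

Fix a component $\Gamma$ of $\del\Om$, and let $G_\Gamma$ be the component of $\widehat\C\setminus\Gamma$ that contains $\Om$.
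This domain is simply connected, and $G_\Gamma\setminus\Om$ is compact.
Let $F$ be a conformal map from the unit disk onto $G_\Gamma$.
If $b$ is small enough, then
$$f(w)=f_\Gamma(w)=F\left(e^{iw}\right)$$
maps $\T\times(0,4b)$ conformally into $\Om$.
We use the same $b$ for all of the finitely many components.
The set $\Om\setminus\bigcup_\Gamma f_\Gamma(\T\times(0,b))$ is then compact.
Define
$$q(x+iy)=\left|f'(x+i|y|)\right|^2\ \text{ for } 0<|y|<3b,\qquad q=0\ \text{ for } |y|\ge3b.$$
Since $f$ is bounded and univalent, the Cauchy estimates and Koebe's distortion theorem give \eqref{qAssump}.

\begin{lem}[Size of the weight]
\label{sizeLemma}
The density $q$ has the following properties.
\begin{enumerate}
\item There is $p>1$ with $q\in L^p$. If $1<p_0<p$ and $\frac p{2p-1}<\gamma<1$, then $\Theta\le C\la^\gamma$.
\item If $\Gamma$ is a chord-arc curve, then $p_0>1$ can be chosen so that $\Theta\le C\sqrt\la\log\la$.
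\end{enumerate}
\end{lem}

\begin{proof}
(1) Smith and Stegenga \cite{SS91} proved that in a H\"older domain, $\int_\Om\exp\left(\varepsilon k_\Om(z_0,z)\right)dz<\infty$ for some $\varepsilon>0$.
By the Schwarz lemma, the hyperbolic metric of $G_\Gamma$ is at most $2|dz|/\dist(z,\del\Om)$ in $\Om$.
The hyperbolic distance in $G_\Gamma$ from $z_0$ to $f(w)$ is at least $\log\frac1y-C$.
Hence, for $0<y<3b$,
$$|f'(w)|\le\frac Cy\le C\exp\left(2k_\Om(z_0,f(w))\right).$$
Changing variables shows that $q\in L^p$ with $p=1+\frac\varepsilon4$.

For $|y|\le\rho\le1$, we have $m(t,\rho)^{2p_0}\le C\mathcal M\left[(1+q)^{p_0}\right](t+iy)$.
We raise this to the power $p/p_0$, integrate over $t\in\T$ and $|y|\le\rho$, and use the maximal theorem to get
$$\norm{m(\cdot,\rho)}_{L^{2p}(\T)}\le C\rho^{-\frac1{2p}}.$$
In the integral \eqref{ThetaDef}, we have $\La\rho m\ge1$, and so $\La m\le(\La m)^{2\gamma}\rho^{2\gamma-1}$.
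The logarithm in \eqref{ThetaDef} lies in every $L^\sigma(\T)$ with $\sigma<\infty$, and $p/\gamma>1$.
H\"older's inequality therefore gives
$$\Theta\le C\La^{2\gamma}\int_0^1\rho^{2\gamma-1}\norm{m(\cdot,\rho)}_{L^{2p}(\T)}^{2\gamma}\frac{d\rho}\rho\le C\la^\gamma\int_0^1\rho^{2\gamma-1-\frac\gamma p}\,\frac{d\rho}\rho.$$
The last integral converges because $\gamma>\frac p{2p-1}$.

(2) By Lavrentiev's theorem, the Riemann map onto the interior of a chord-arc curve has derivative in the Hardy space $H^\sigma$ for some $\sigma\in(1,2)$; see \cite{JK82} or \cite[Chapter 7]{Pom92}.
If $\infty\in G_\Gamma$, we apply this after a M\"obius transformation whose pole lies outside $\overline{G_\Gamma}$.
In either case, the nontangential maximal function
$$N(t)=\sup\left\{|f'(x+iy)|:|x-t|\le y,\ 0<y<3b\right\}$$
belongs to $L^\sigma(\T)$.
Choose $1<p_0<\sigma_1<\sigma$ with $q\in L^{p_0}$, and put $N_*=\left(\mathcal M[N^{\sigma_1}]\right)^{1/\sigma_1}\in L^\sigma(\T)$.
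For $x+iy\in B(t,R)$ with $0<y<3b$, we have $|f'(x+iy)|\le N(x)$ and
$$|f'(x+iy)|^{\sigma_1}\le\frac1{2y}\int_{x-y}^{x+y}N^{\sigma_1}\le\frac{2R}yN_*(t)^{\sigma_1}.$$
Thus, with $\nu=\frac{2p_0-\sigma_1}{\sigma_1}\in(0,1)$,
$$q(x+iy)^{p_0}\le N(x)^{\sigma_1}\left(\frac{2R}y\right)^\nu N_*(t)^{2p_0-\sigma_1}.$$
Averaging over $B(t,R)$ shows that $m(t,\rho)\le C(1+N_*(t))$ for every $\rho>0$.
By \eqref{rProps}, $\int_{r(t)}^1\frac{d\rho}\rho\le C\log\la$.
Therefore $\Theta\le C\La\log\la\,\norm{1+N_*}_{L^\sigma(\T)}$.
\end{proof}

The Dirichlet integral is conformally invariant.
So if $u\in H^1(\Om)$, then $u\circ f\in H^1(\T\times(0,3b))$, with norm at most $C\norm{u}_{H^1(\Om)}$.
Since $q\in L^{p_0}$, Rellich's theorem on the half-cylinders shows that $H^1(\Om)$ embeds compactly in $L^2(\Om)$.
In particular, $H$ has discrete spectrum for both boundary conditions.

\begin{lem}[Transformation of the equation]
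\label{transformLemma}
For $u\in\mathcal E_\la$, let $\mathcal Tu$ be the extension of $u\circ f$ to $Y$ that is odd in $y$ in the Dirichlet case and even in $y$ in the Neumann case.
Then $\norm{\mathcal Tu}_{H^1(Y)}\le C\norm{u}_{H^1(\Om)}$ and, in the weak sense,
$$-\Delta(\mathcal Tu)=q\,\mathcal T(Hu)\ \text{ in } Y.$$
\end{lem}

\begin{proof}
In the Dirichlet case, $u$ is an $H^1$ limit of functions in $C_c^\infty(\Om)$, so $u\circ f$ has zero trace on $y=0$.
In both cases, then, $\mathcal Tu\in H^1(Y)$ with the stated bound.

It is enough to test the equation against $\zeta\in C_c^\infty(Y)$ with the same parity as $\mathcal Tu$.
The function $\tilde\zeta=\zeta\circ f^{-1}$, extended by zero to $\Om$, is bounded and has finite Dirichlet integral.
Thus $\tilde\zeta\in H^1(\Om)$.
If $\zeta$ is odd, it is a bounded $H^1$ limit of smooth functions that vanish near $y=0$, so $\tilde\zeta\in H_0^1(\Om)$.
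In either case, $\int_\Om\gr u\cdot\gr\tilde\zeta=\int_\Om(Hu)\tilde\zeta$, and a change of variables gives the conclusion.
\end{proof}

\section{Proof of Theorem \ref{mainThm}}
\label{mainProof}

The argument has three steps.
\begin{itemize}
\item Normalize the iterates $H^ku$ so that they decay geometrically in $k$.
\item Transfer them to the cylinder and use Proposition \ref{iterativeProp} to bound $u$ in all of $\Om$ by its iterates on a compact set.
\item Discard the high iterates, and bound the remaining ones by $\norm{u}_{L^2(E)}$ through interior analyticity.
\end{itemize}
For the last step, we need the following result of Vessella \cite{Ves99}, in the form given in \cite[Theorem 4]{AEWZ14}.

\begin{thm}[Propagation of smallness]
\label{analyticThm}
Let $u$ be real analytic in a disk $B_{2R}$, with $|\del^\beta u|\le M|\beta|!\,(\varrho R)^{-|\beta|}$ there for all multi-indices $\beta$, where $0<\varrho\le1$.
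Let $E\subset B_R$ have positive measure.
Then there exist $C>0$ and $\theta\in(0,1)$, depending only on $\varrho$ and $|E|/|B_R|$, so that
$$\norm{u}_{L^\infty(B_R)}\le CM^{1-\theta}\left(\fint_E|u|\right)^\theta.$$
\end{thm}

\begin{proof}[Proof of Theorem \ref{mainThm}]
Let $u\in\mathcal E_\la$ with $\norm{u}_{L^2(\Om)}=1$, and put $\delta=\norm{u}_{L^2(E)}\le1$.
Choose $p>1$ so that Lemma \ref{sizeLemma}(1) holds for every boundary component, and fix $\gamma_0\in\left(\frac p{2p-1},1\right)$.
Set $L=\la^{\gamma_0}$ in general, and $L=\sqrt\la\log\la$ in the chord-arc case.
Then $L\ge\sqrt\la$, and Lemma \ref{sizeLemma} gives $\Theta\le CL$ for every component.

\textbf{Step 1.}
With $\alpha_k$ from \eqref{alphaDef}, define
$$b_0=1,\qquad b_{k+1}=\frac{b_k}{\alpha_k},\qquad u_k=b_kH^ku.$$
Then $Hu_k=\alpha_ku_{k+1}$.
Moreover,
\begin{equation}
\label{bBound}
b_k(2\la)^k=\prod_{j=1}^k\max\left\{1,\left(\frac{4\sqrt\la}j\right)^{\frac12}\right\}\le\max_{n\ge0}\left(\frac{(4\sqrt\la)^n}{n!}\right)^{\frac12}\le e^{2\sqrt\la}.
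\end{equation}
Since $u\in\mathcal E_\la$, it follows that
\begin{equation}
\label{tail}
\norm{u_k}_{H^1(\Om)}^2\le(1+\la)\,e^{4\sqrt\la}\,4^{-k}.
\end{equation}

\textbf{Step 2.}
Let $K\subset\Om$ be a closed neighborhood, compact in $\Om$, of the set $\Om\setminus\bigcup_\Gamma f_\Gamma(\T\times(0,b))$ and of each set $f_\Gamma(\T\times[b,2b])$.
By Lemma \ref{transformLemma} and \eqref{tail}, the functions $v_k=\mathcal Tu_k$ satisfy the hypotheses of Proposition \ref{iterativeProp} for every $\Gamma$.
We apply the proposition, change variables back to $\Om$, and sum over $\Gamma$.
Adding the integral of $u^2=u_0^2$ over $K$, we obtain
$$1=\int_\Om u^2\le e^{C_1L}\sum_{k\ge0}\norm{u_k}_{H^1(K)}^2.$$
Let $n=\lceil C_2L\rceil$ with $C_2\ge1$.
If $C_2$ is large, then \eqref{tail} shows that the terms with $k>n$ contribute at most $\frac12$ to the right side.
Therefore,
\begin{equation}
\label{finiteSum}
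1\le2e^{C_1L}\sum_{k=0}^n\norm{u_k}_{H^1(K)}^2.
\end{equation}

\textbf{Step 3.}
The function $\cosh\left(t\sqrt H\right)u$ is harmonic in $\Om\times\R$, and its $L^2$ norm on $\Om\times(-1,1)$ is at most $2e^{\sqrt\la}$.
Hence each compact $K'\subset\Om$ has a neighborhood in $\C^2$, independent of $\la$, to which $u$ extends holomorphically with $|u|\le Ce^{\sqrt\la}$.
Take $K'$ to be a compact neighborhood of $K$.
We apply Theorem \ref{analyticThm} in a small disk that meets $E$ in positive measure, and then along finitely many chains of overlapping disks.
This gives $\sup_{K'}|u|\le Ce^{\sqrt\la}\delta^\theta$ for some $\theta>0$.

The two-constants theorem, used in each of the two complex variables in turn, extends this bound to polydisks of a fixed radius centered at the points of $K$, with a smaller $\theta>0$.
The Cauchy estimates then yield
$$\norm{H^ku}_{H^1(K)}\le C^{k+1}(2k+1)!\,e^{\sqrt\la}\delta^\theta.$$
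Using \eqref{bBound} and $n\ge\sqrt\la$, we find that for $k\le n$,
$$\norm{u_k}_{H^1(K)}\le e^{3\sqrt\la}\left(\frac{Cn^2}\la\right)^n\delta^\theta.$$
Substituting into \eqref{finiteSum} shows that $\delta>0$ and
$$\log\frac1\delta\le CL\log\left(2+\frac{L}{\sqrt\la}\right).$$
When $L=\la^{\gamma_0}$, this is \eqref{spec} for any $\gamma\in(\gamma_0,1)$.
When $L=\sqrt\la\log\la$, it is \eqref{specLip}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
Miller \cite[Theorem 2.2]{Mil10} showed that if a nonnegative self-adjoint operator $H$ satisfies \eqref{spec} for some $\gamma\in(0,1)$ and all large $\la$, then for $0<T\le1$ and all $u_0\in L^2(\Om)$,
\begin{equation}
\label{obs}
\norm{e^{-TH}u_0}_{L^2(\Om)}^2\le C_T\int_0^T\norm{e^{-tH}u_0}_{L^2(E)}^2\,dt,
\end{equation}
where $C_T=\exp\left(CT^{-\gamma/(1-\gamma)}\right)$.
By duality, \eqref{obs} is equivalent to null controllability in time $T$ with a control of norm at most $\sqrt{C_T}\norm{u_0}_{L^2(\Om)}$.
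For $T>1$, we extend the control by zero.
In the chord-arc case, \eqref{specLip} implies \eqref{spec} for every $\gamma>\frac12$, which gives the last assertion.
\end{proof}

\end{document}
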